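\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\Si}{\Sigma^\infty_+}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\trf}{\mathrm{trf}}
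\newcommand{\asm}{\mathrm{asm}}
\newcommand{\Iso}{\mathrm{Iso}}

\title{Cyclic Permutations, Cyclotomic Units\\ and a $p$-adic Bismut--Lott Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theory of higher analytic torsion rests on the index theorem of Bismut and Lott, which computes the odd characteristic classes of the fiberwise cohomology of a flat bundle. A $p$-adic local system on a scheme has characteristic classes of the same kind. We prove the index theorem for them in every degree $2i-1\geq3$, for every smooth projective morphism of noetherian $\Z[1/p]$-schemes and every lisse $\Z_p$-sheaf. The formula has one more term than the classical one: an additive genus of the relative tangent bundle, whose coefficients are multiples of the Deligne--Soul\'e cyclotomic elements. As an application, we compute the classes of the Tate module of an abelian scheme. Neither heat kernels nor Morse functions are available in this setting. We replace them by the fixed point theory of cyclic permutations and by the Segal conjecture.
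\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

In \cite{BL}, Bismut and Lott proved a Riemann--Roch theorem for flat vector bundles. A flat complex bundle $F$ on a manifold $M$ has characteristic classes $h_i(F)\in H^{2i-1}(M,\mathbb R)$. If $M\to S$ is a smooth fibration with closed fiber $Z$, then
\begin{equation}\label{BLformula}
\sum_q(-1)^qh_i\big(H^q(Z,F)\big)=\int_Ze(TZ)\,h_i(F).
\end{equation}
The analytic torsion form is a transgression of \eqref{BLformula}. On the topological side, Dwyer, Weiss and Williams \cite{DWW} lifted \eqref{BLformula} to algebraic $K$-theory, by factoring the Euler characteristic of the fibration through the assembly map. This gives a second higher torsion. A third, based on Morse theory, is due to Igusa and Klein \cite{Ig}.

The work on comparing these invariants divides them into two parts. The \emph{relative part} is obtained by subtracting the invariant of the trivial bundle of the same rank. Puchol and Yan \cite{PY} compared the relative analytic and combinatorial torsions under a Thom--Smale hypothesis, using the fact that small balls around degenerate critical points do not contribute to them. The \emph{part with trivial coefficients} was treated by Puchol, Zhang and Zhu \cite{PZZ}. It involves the additive genus of Bismut and Goette \cite{BG}, whose coefficients are given by $\zeta'(-2j)$, integrated against the Euler class.

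The arithmetic counterpart of a flat bundle is a lisse $\Z_p$-sheaf $\cF$ on a scheme $X$. Lazard's computation \cite{La} of the continuous cohomology of $\GL_r(\Z_p)$ gives classes $\ell_i(\cF)\in H^{2i-1}(X,\Q_p)$. They underlie the $p$-adic Borel regulator of Huber and Kings \cite{HK}. For a curve over a field, $\ell_2$ is the volume introduced by Pappas \cite{Pa}. Pan and Petrov \cite{PP} have studied all the $\ell_i$, and over $p$-adic fields they relate them to Chern classes of the bundles given by Hodge--Tate theory.

One would like to know what becomes of \eqref{BLformula}. For $i=1$ this is the problem of the determinant of cohomology, studied by Deligne, S.~Saito and T.~Saito; see \cite{Sa,UYZ}, and \cite{AP} for a $K$-theoretic refinement over a field. For varieties over $\C$ and any $i$, the answer follows from \cite{DWW}. Over a number field or a $p$-adic field, however, the classes $\ell_i$ have components in Galois cohomology which the complex points do not see. To our knowledge, no general index theorem was known for them when $i\geq2$.

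In this paper we prove such a theorem, following the same division into two parts. The relative part obeys the exact analogue of \eqref{BLformula}. The part with trivial coefficients, which vanishes in \eqref{BLformula}, does not vanish here. It has the same shape as the Bismut--Goette term, with cyclotomic elements in place of the derivatives of $\zeta$.

\subsection{Basic settings}

Fix a prime $p$ and an integer $i\geq2$. For a noetherian $\Z[1/p]$-scheme $S$, put
\[
H^q(S,\Z_p(j))=\varprojlim_mH^q(S_{\text{\'et}},\Z/p^m(j)),\qquad H^q(S,\Q_p(j))=H^q(S,\Z_p(j))[1/p].
\]
This is continuous \'etale cohomology whenever the groups at finite level are finite, for instance if $S$ is of finite type over $\Z[1/p]$ or over a $p$-adic field.

By \cite{La}, $H^*_{\rm cont}(\GL_r(\Z_p),\Q_p)=H^*(\mathfrak{gl}_r(\Q_p))$ is an exterior algebra on $\ell_1,\dots,\ell_r$. Here $\ell_i$ is represented by the alternation of $\tr(X_1\cdots X_{2i-1})$, and is zero for $i>r$. For a lisse $\Z_p$-sheaf $V$ on $S$, pulling back along the monodromy of $V/\text{torsion}$ defines $\ell_i(V)\in H^{2i-1}(S,\Q_p)$.

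Let $f:X\to S$ be smooth and projective of relative dimension $d$, with relative tangent bundle $T_f$. Let $\cF$ be a torsion-free lisse $\Z_p$-sheaf of rank $r$ on $X$. The sheaves $R^qf_*\cF$ are lisse, and we write
\[
\ell_i(Rf_*\cF)=\sum_q(-1)^q\,\ell_i(R^qf_*\cF).
\]
For a vector bundle with Chern roots $x_1,\dots,x_d$, put $s_j=\sum_l x_l^j=j!\,\ch_j$.

Finally, let $k$ run through the powers of $p$, and let $\zeta_k$ be compatible primitive $k$-th roots of unity. The \emph{cyclotomic element} of Soul\'e and Deligne \cite{So,De} is
\[
\xi_i=\varprojlim_k\ \mathrm{cores}_{\Z[1/p,\zeta_k]/\Z[1/p]}\big((1-\zeta_k)\otimes\zeta_k^{\otimes(-i)}\big)\ \in\ H^1\big(\Z[1/p],\Z_p(1-i)\big).
\]
It is torsion if $i$ is odd. If $i$ is even it has infinite order, even in $H^1(\Q_p,\Z_p(1-i))$, because its dual exponential is a nonzero multiple of $\zeta(1-i)$ \cite[Chapter III]{Ka}. These two facts are not used in the proofs.

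\subsection{Main result}

\begin{thm}\label{main}
There is a constant $\gamma_i\in\Q_p^\times$, depending only on $p$ and $i$, with the following property. For every smooth projective morphism $f:X\to S$ of noetherian $\Z[1/p]$-schemes, of relative dimension $d$, and every torsion-free lisse $\Z_p$-sheaf $\cF$ of rank $r$ on $X$,
\begin{equation}\label{mainformula}
\ell_i(Rf_*\cF)=f_*\Big(c_d(T_f)\cup\big(\ell_i(\cF)+r\,\gamma_i\,\xi_i\cup s_{i-1}(T_f)\big)\Big)\quad\text{in }H^{2i-1}(S,\Q_p).
\end{equation}
\end{thm}

The sheaf $\cF$ need not be of geometric origin or Hodge--Tate, and $S$ may be singular or of mixed characteristic.

\begin{rem}
The constant $\gamma_i$ only records a normalization. The class $\gamma_i^{-1}\ell_i$ is, up to sign, the class whose restriction to the topological cyclic homology of the sphere is the standard integral class $\lambda_i$ of \S\ref{secTC}. We do not evaluate $\gamma_i$ in closed form. We also prove only the cohomological identity, and do not construct an \'etale torsion class transgressing it.
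\end{rem}

\begin{cor}\label{cor}
Let $i$ be even.
\begin{enumerate}
\item If $f$ is a smooth projective family of curves and $\kappa_{i-1}=f_*(c_1(\Omega_f)^i)$ is its Miller--Morita--Mumford class, then
\[\ell_i(R^1f_*\Z_p)=-\gamma_i\,\xi_i\cup\kappa_{i-1}.\]
\item If $\pi:A\to S$ is a projective abelian scheme with Hodge bundle $\omega=\pi_*\Omega_\pi$, and $2$ is invertible on $S$, then
\[\ell_i(R^1\pi_*\Z_p)=\frac{\gamma_i}{\zeta(1-i)}\ \xi_i\cup s_{i-1}(\omega).\]
\end{enumerate}
\end{cor}

For Jacobians the two formulas agree, by Mumford's relation $s_{i-1}(\omega)=-\zeta(1-i)\kappa_{i-1}$ \cite{Mu}. For a Kodaira fibration over a number field $K$, the first one shows that the volume of $R^1f_*\Z_p$ is a nonzero multiple of $\xi_2\in H^1(K,\Q_p(-1))$. So the last term of \eqref{mainformula} cannot be omitted.

The main step towards Theorem \ref{main} is an integral statement, Theorem \ref{int1}. It is an \'etale form, in topological cyclic homology, of the factorization through assembly found in \cite{DWW}.

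\subsection{Main ideas and difficulties}

The proofs of \eqref{BLformula} localize the problem on small pieces of the fiber, over which the flat bundle is trivial. The excision argument of \cite{PY} is of this kind too. A scheme has no small balls, so we localize at fixed points instead.

We first express $\ell_i$ through topological cyclic homology $\TC$. The class in $\TC$ of a perfect module $P$ determines the equivariant traces of the cyclic permutations of $P^{\otimes k}$. Over the sphere spectrum, the Segal conjecture shows that these traces nearly determine the class in return. We therefore lift $Rf_*(\cF/p^n)$ to the stable cohomotopy of the frame bundle $Y\to X$ of $\cF/p^n$. The traces are then those of the maps
\[
(y_1,\dots,y_k)\longmapsto(gy_k,y_1,\dots,y_{k-1})
\]
of the fiber power $Y^k$, where $g$ is a deck transformation. If $g\neq1$ there are no fixed points, and this gives the relative formula. For the cyclic permutation $\sigma$ of $X^k$, the fixed locus is the diagonal. There $1-d\sigma$ has normal eigenvalues $1-\zeta_k^a$. Over $\C$ these can be deformed to $1$. Over a number field their Kummer classes survive, and add up to $\xi_i$.

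Two points need care. The group $\GL_r(\Z/p^n)$ changes with $n$, so all denominators must be bounded independently of $n$. It is also not a $p$-group, so the traces leave an indeterminacy, on which $\ell_i$ has to be shown to vanish.

The use of cyclic permutations in fixed point theory is due to Fuller \cite{Fu}. Its relation to topological Hochschild homology is developed in \cite{MP,CLMPZ}, and Lemma \ref{fuller} is a version of that relation for families. Nori \cite{No} used cyclic powers to prove the coherent Riemann--Roch theorem. Soul\'e's elements were first combined with $\TC$ by B\"okstedt, Hsiang and Madsen \cite{BHM}. The twists $\Z_p(1-i)$ with $i$ even also occur in the work of Feng, Galatius and Venkatesh \cite{FGV} on symplectic $K$-theory. The fixed point formula that we use is due to Hoyois \cite{Ho}.

\subsection{Organization of the paper}

There are three parts. In Part \ref{PI} we recall the background, express $\ell_i$ through $\TC$, state three intermediate results and deduce Theorem \ref{main} from them. Part \ref{PII} contains the results on equivariant traces and the local computation along the diagonal. In Part \ref{PIII} we prove the intermediate results and Corollary \ref{cor}.

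\subsection{Notations and conventions}

We work with $\infty$-categories. \textbf{All spectra, tensor products of spectra and colimits of spectra are $p$-completed.} The sphere spectrum is $\Sp$, and abelian groups are identified with Eilenberg--MacLane spectra. A spectrum has \emph{finite type} if it is bounded below and its homotopy groups are finitely generated over $\Z_p$. For a space $B$, we write $LB$ for the free loop space, with its action of the circle $\TT$, and $\Sp^B$ for the function spectrum.

The letter $k$ denotes a power of $p$. The cyclic group $C=C_k\subset\TT$ has generator $\sigma=e^{2\pi\sqrt{-1}/k}$ and standard character $\chi$. Genuine and homotopy fixed points are written $E^C$ and $E^{hC}$; in particular $\Sp^C$ always means genuine fixed points. Powers of an $S$-scheme are taken over $S$.

\part{Regulators and the index formula}\label{PI}

\section{Preliminaries}

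\subsection{\'Etale sheaves of spectra}

Let $O=\Z[1/p]$ if $p$ is odd, and $O=\Z[1/2,\sqrt{-1}]$ if $p=2$. Call a scheme \emph{admissible} if it is of finite type over $O$. An admissible scheme $S$ has finite $p$-cohomological dimension, and the groups $H^q(S,\Z/p)$ are finite \cite{SGA,Mi}. For $O$ and its finite \'etale extensions, locally constant $p$-primary sheaves have no cohomology above degree $2$ \cite[Chapter II]{Mi}.

For $S$ admissible, let $D(S)$ be the category of $p$-complete \'etale hypersheaves of spectra. Bachmann \cite{Ba} shows that Postnikov towers converge in $D(S)$, that $\Gamma(S,-)$ preserves colimits, and that $D(S)$ is equivalent to the $p$-completed \'etale motivic stable category. There is thus a symmetric monoidal functor $\mathrm{SH}(S)\to D(S)$, compatible with base change. If $g:Y\to S$ is smooth and projective, the image of $\Si Y$ is dualizable, with dual
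\[P(Y):=g_*\Sp.\]
We have $P(Y\times_SY')=P(Y)\otimes P(Y')$ and $P(Y)\otimes\Z/p^m=Rg_*\Z/p^m$.

The spectrum $A_S=\Gamma(S,\Sp)$ is bounded below and has finite mod $p$ homology, so it is a perfect $\Sp$-module. For any spectrum $E$ we have $\Gamma(S,E)=A_S\otimes E$, and this commutes with limits and colimits in $E$. Put
\[H^q(S;E)=\pi_{-q}\Gamma(S,E).\]
If $E$ has finite type, these are finitely generated $\Z_p$-modules. Towers of such modules have vanishing $\lim^1$.

For $f:X\to S$ smooth and projective, the Becker--Gottlieb transfer $\int_X:H^q(X;E)\to H^q(S;E)$ sends $\alpha$ to the trace of multiplication by $\alpha$, viewed as a map $P(X)\to P(X)\otimes\Sigma^qE$. It is natural in $E$. For $E=\Z/p^m$, Poincar\'e duality and the self-intersection formula for the diagonal $\Delta$ give
\begin{equation}\label{transfer}
\int_X\alpha=f_*\Delta^*\big((\alpha\boxtimes1)\cup\Delta_*1\big)=f_*\big(c_d(T_f)\cup\alpha\big).
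\end{equation}

An automorphism $\phi$ of a vector bundle on $Z$ acts on its Thom spectrum, which is invertible. This defines a unit $\langle\phi\rangle\in H^0(Z;\Sp)$. The following is the image in $D(S)$ of \cite[Theorem 1.3]{Ho}.

\begin{thm}[Hoyois]\label{hoyois}
Let $h$ be an endomorphism of a smooth projective $S$-scheme $Y$. Suppose that $h$ has regular fixed points: the fixed scheme $Z$ is smooth over $S$, and $1-dh$ is invertible on the conormal bundle of $Z$. Then the trace of $h$ on $P(Y)$ is $\int_Z\langle1-dh\rangle$.
\end{thm}

\subsection{Review of topological cyclic homology}\label{secTC}

We refer to \cite{BHM,HM,NS}. For a connective cyclotomic spectrum $E$ there are cofiber sequences
\begin{equation}\label{fund}
E_{hC_k}\longrightarrow E^{C_k}\longrightarrow E^{C_{k/p}},
\end{equation}
where the last term is zero if $k=1$. The first map, followed by $E^{C_k}\to E^{hC_k}$, is the norm. The limit along the second maps is $\TR(E)$, and there is a fiber sequence
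\[
\Sigma^{-1}\TR(E)\xrightarrow{\ \partial\ }\TC(E)\longrightarrow\TR(E)\xrightarrow{1-\Fr}\TR(E).
\]
This sequence is compatible with products. Hence, up to sign, the composite
\begin{equation}\label{delta}
\Sigma^{-1}\TC(E)\to\Sigma^{-1}\TR(E)\xrightarrow{\partial}\TC(E)\quad\text{is multiplication by }\delta:=\partial(1)\in\pi_{-1}\TC(\Sp).
\end{equation}
The functor $\TC$ preserves colimits of connective cyclotomic spectra \cite[\S2]{CMM}.

Let $G$ be a finite group and $E=\THH(\Sp[G])=\Si LBG$. Applying $\TC$ to the inclusion of the constant loops gives the assembly map
\[\asm:\Si BG\otimes\TC(\Sp)\longrightarrow\TC(\Sp[G]).\]
By \cite[\S5]{BHM}, $\TC(\Sp[G])$ has finite type, and the tom Dieck splitting gives
\begin{equation}\label{tD}
\TR(E)\simeq\prod_{j\geq0}E_{hC_{p^j}},\qquad\Fr(y_0,y_1,y_2,\dots)=(\varphi y_0+\trf\,y_1,\ \trf\,y_2,\ \dots).
\end{equation}
Here $\varphi$ is induced by the $p$-th power map on loops, and $\trf$ is the transfer. The splitting is natural, so it also applies to the cofiber of $\Si BG\to E$.

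For $G=1$, the components with $j\geq1$ give a map
\[\TC(\Sp)\longrightarrow\varprojlim_{\trf}\Si BC_k\simeq\Sigma\Si B\TT.\]
It is a rational isomorphism on homotopy groups of positive degree. The group $\pi_j\TC(\Sp)\otimes\Q$ is $\Q_p$ for $j=0$ and for odd $j\geq-1$, and is zero otherwise \cite[\S5]{BHM}. Let
\[\lambda_i:\TC(\Sp)\to\Sigma^{2i-1}\Z_p\]
be the pullback of the standard generator of $H^{2i-1}(\Sigma\Si B\TT;\Z_p)$.

For a finite $p$-group $H$, the map from the genuine to the homotopy fixed points of $\Sp$ is an equivalence. This is the Segal conjecture, proved by Carlsson \cite{Ca}. Let $t\in H^1(BC;\Z/k)$ be given by $t(\sigma)=1$, and let $u=c_1(\chi)$. Define
\[
\beta_k:\ \Sp^{hC}\simeq\Sp^C\longrightarrow\Si BC\xrightarrow{\ tu^{i-1}\ }\Sigma^{2i-1}\Z/k,
\]
where the first arrow is the projection onto the summand of free orbits. The map $\Sigma\Si B\TT\to\Si BC$ induces integration along the fibers of $BC\to B\TT$, which takes $tu^{i-1}$ to $\pm u^{i-1}$. Therefore
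\begin{equation}\label{lambdamodk}
\lambda_i\bmod k=\pm\,\beta_k\circ\big(\TC(\Sp)\to\Sp^{hC}\big).
\end{equation}

We need two facts about $\TC(\Z_p)$.
\begin{enumerate}
\item[(a)] The unit $\iota:\TC(\Sp)\to\TC(\Z_p)$ is a rational equivalence of spectra of finite type. Indeed, its fiber is the completed fiber of the map from the $K$-theory of the sphere to $K(\Z)$ \cite{DGM}, and the homotopy groups of that fiber are finite \cite{Dw}.
\item[(b)] We have $\TC(\Z_p)=\varprojlim\TC(\Z/p^n)$. Each $\TC(\Z/p^n)$ has finite type, and its connective cover is $K(\Z/p^n)$ \cite{HM}.
\end{enumerate}

\subsection{Families of perfect modules}\label{secfam}

For a profinite set $\Pi=\varprojlim\Pi_\alpha$ and a spectrum $E$, put $E_\Pi=\varinjlim E^{\Pi_\alpha}$. This functor of $\Pi$ is left Kan extended from finite sets, and on finite sets it is right Kan extended from a point. So natural transformations $E_\Pi\to E'_\Pi$ are the same as maps $E\to E'$.

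Let $S$ be noetherian. Choose a pro-\'etale hypercover $U_\bullet\to S$ by w-contractible affine schemes \cite{BS}, and put $\Pi_\bullet=\pi_0U_\bullet$. If $E$ has finite type, pro-\'etale descent identifies $\mathrm{Tot}\,E_{\Pi_\bullet}$ with $\varprojlim_n\Gamma(S_{\text{\'et}},(\tau_{\leq n}E)/p^n)$. For admissible $S$ this is $\Gamma(S,E)$. In general we take it as the definition of $\Gamma(S,E)$.

Let $R$ be one of $\Sp[G]$, $\Z_p$, $\Z/p^n$. A \emph{family of perfect $R$-modules} over $S$ is an object $P$ of $\mathrm{Tot}\,\Perf(R_{\Pi_\bullet})$. The functors $\THH$ and $\TC$ commute with finite products and filtered colimits of connective ring spectra. Thus $\THH(R_\Pi)=\THH(R)_\Pi$ and $\TC(R_\Pi)=\TC(R)_\Pi$, and the cyclotomic trace gives a class
\[[P]\in H^0(S;\TC(R)).\]
It is additive in cofiber sequences and natural in exact functors between the categories $\Perf(R)$. Refining hypercovers shows that it is independent of $U_\bullet$ and commutes with pullback.

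Lisse sheaves and the complexes $Rf_*\cF$, $Rf_*(\cF/p^n)$ are examples of families. Here is the example that matters most.

\begin{lem}\label{perfect}
Let $S$ be admissible, $f:X\to S$ smooth and projective, and $Y\to X$ a torsor under a finite group $G$. Then $P(Y)$ is a family of perfect $\Sp[G]$-modules. For $N:BG\to\Perf(\Z/p^n)$, with associated local system $N_Y$ on $X$, we have $P(Y)\otimes_GN\simeq Rf_*N_Y$, naturally in $N$.
\end{lem}
\begin{proof}
The direct image of $\Sp$ from $Y$ to $X$ is the locally free $\Sp[G]$-module of rank one attached to the torsor. Its tensor product with $N$ is $N_Y$, and $f_*$ preserves colimits. This proves the second assertion.

The connected components of a w-contractible affine scheme $U$ are strictly henselian. So $\Gamma(U,-)$ is a symmetric monoidal functor from $D(S)$ to $\Sp_\Pi$-modules, where $\Pi=\pi_0U$. The module $\Gamma(U,P(Y))$ is bounded below. Its tensor product with $\mathbb F_p$ is perfect over $\mathbb F_p[G]_\Pi$, by smooth and proper base change with coefficients in $\mathbb F_p[G]$. Finitely generated projective modules lift from $\mathbb F_p[G]_\Pi$ to the complete ring $\Sp[G]_\Pi$. Induction on the Tor-amplitude now shows that $\Gamma(U,P(Y))$ is perfect.
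\end{proof}

\section{Lazard Classes and Topological Cyclic Homology}

Let $\rk:\TC(\Z_p)\to\THH(\Z_p)\to\Z_p$ be the natural ring map. We use the same symbol for $\TC(\Z/p^n)\to\Z/p^m$ when $n\geq m$. Let $\mu$ denote multiplication in $\TC$.

\begin{lem}\label{derivation}
There are a map $\rho:\TC(\Z_p)\to\Sigma^{2i-1}\Z_p$ and an integer $N_i\neq0$ such that $\rho\circ\iota=N_i\lambda_i$ and
\begin{equation}\label{leibniz}
\rho\circ\mu=\rho\otimes\rk+\rk\otimes\rho.
\end{equation}
For each $m$ and all large $n$, the reduction of $\rho$ modulo $p^m$ comes from a map $\rho_m:\TC(\Z/p^n)\to\Sigma^{2i-1}\Z/p^m$ which also satisfies \eqref{leibniz}. Two such maps agree after increasing $n$.
\end{lem}
\begin{proof}
By (a), a nonzero multiple of $\lambda_i$ extends to a map $\rho$. The only even rational homotopy group of $\TC(\Z_p)$ is $\Q_p\cdot1$, in degree $0$. So $\pi_{2i-1}(\TC(\Z_p)^{\otimes2})\otimes\Q$ is spanned by elements $z\otimes1$ and $1\otimes z$. The two sides of \eqref{leibniz} agree on these. As $\TC(\Z_p)^{\otimes 2}$ has finite type, their difference is torsion, and it vanishes once $\rho$ is replaced by a multiple.

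By (b), the groups $\pi_j(\TC(\Z/p^n)/p)$ form a tower of finite groups with finite limit $\pi_j(\TC(\Z_p)/p)$. Such a tower is pro-isomorphic to its limit. The spectra are uniformly bounded below, so
\[H^*(\TC(\Z_p);\Z/p^m)=\varinjlim_nH^*(\TC(\Z/p^n);\Z/p^m),\]
and likewise for the tensor squares. This gives the remaining assertions.
\end{proof}

\begin{lem}\label{lazard}
There is $b_i\in\Q_p^\times$ such that $\rho[V]=b_i\,\ell_i(V)$ in $H^{2i-1}(S,\Q_p)$ for every lisse $\Z_p$-sheaf $V$ on a noetherian $\Z[1/p]$-scheme $S$.
\end{lem}
\begin{proof}
A torsion lisse sheaf becomes constant on a finite \'etale cover, so its class vanishes rationally. We may thus assume that $V$ is torsion-free, of rank $r$.

Let $M$ be the standard representation of $\GL_r(\Z/p^n)$. The classes $\rho_m[M]$ define an element $\alpha_r\in H^{2i-1}_{\rm cont}(\GL_r(\Z_p),\Z_p)$, and $\rho[V]$ is its pullback. The $\alpha_r$ are additive under block sums. So rationally they define a primitive element of the exterior Hopf algebra on $\ell_1,\ell_2,\dots$, which must be $b_i\ell_i$ for some $b_i\in\Q_p$.

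Suppose that $b_i=0$. By homological stability for local rings \cite{vdK}, there is an $r$ such that $H_{2i-1}(\GL_r(\Z/p^n))\to H_{2i-1}(\GL(\Z/p^n))$ is onto for all $n$. Choose $c\geq1$ with $c\,\alpha_r=0$. Let $z\in\pi_{2i-1}\TC(\Z_p)$. By (b), $\rho(z)$ modulo $p^m$ is the value of $\rho_m[M]$ on a lift of the Hurewicz image of an element of $K_{2i-1}(\Z/p^n)$. Hence $c\,\rho(z)=0$ for all $z$. This contradicts $\rho\circ\iota=N_i\lambda_i$.
\end{proof}

\section{Intermediate Results}

In the three theorems below, $S$ is admissible and $f:X\to S$ is smooth and projective of relative dimension $d$. They are proved in Part \ref{PIII}.

\begin{thm}\label{int1}
Let $Y\to X$ be a torsor under a finite group $G$. Let $e\geq1$ be such that $p^e-1$ is divisible by the prime-to-$p$ part of the exponent of $G$. Then
\[[P(Y)]=\asm(w)+x'\quad\text{in }H^0(S;\TC(\Sp[G])),\]
where $w\in H^0(S;\Si BG\otimes\TC(\Sp))$, the image of $x'$ in $H^0(S;\THH(\Sp[G]))$ is zero, and
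\[e\,x'\in\delta\cdot H^{-1}(S;\TC(\Sp[G])).\]
If $G$ is a $p$-group, then $[P(Y)]$ lies in the image of the assembly map.
\end{thm}

The next theorem is the relative formula, with a denominator that does not depend on $m$ or $n$.

\begin{thm}\label{int2}
Let $m$, $n$, $\rho_m$ be as in Lemma \ref{derivation}. For a locally constant sheaf $\cF_n$ of free $\Z/p^n$-modules of rank $r$ on $X$,
\[r!\,\Big(\rho_m[Rf_*\cF_n]-r\,\rho_m[Rf_*\Z/p^n]-f_*\big(c_d(T_f)\cup\rho_m[\cF_n]\big)\Big)=0\quad\text{in }H^{2i-1}(S,\Z/p^m).\]
\end{thm}

The last one treats trivial coefficients. Put $D_i=(1+2p)^{i-1}-1$, which is nonzero because $i\geq2$.

\begin{thm}\label{int3}
There is a sign $\varepsilon_i$, depending only on $p$ and $i$, such that
\[D_i\,\Big(\lambda_i[P(X)]-\varepsilon_i\,\xi_i\cup f_*\big(c_d(T_f)\cup s_{i-1}(T_f)\big)\Big)=0\quad\text{in }H^{2i-1}(S,\Z_p).\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
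Pullback along a finite \'etale cover is injective on rational cohomology, so we may assume that $S$ is an $O$-scheme. Write $S$ as a limit of admissible schemes with affine transition maps. For each $n$, the morphism $f$ and the sheaf $\cF/p^n$ descend to one of them. Hence the identity of Theorem \ref{int2} holds over $S$ for $\cF/p^n$. Passing to the limit over $m$ gives
\[\rho[Rf_*\cF]=r\,\rho[Rf_*\Z_p]+f_*\big(c_d(T_f)\cup\rho[\cF]\big)\quad\text{in }H^{2i-1}(S,\Q_p).\]
Over an admissible base, $[Rf_*\Z_p]=\iota[P(X)]$. Applying Theorem \ref{int3} to a model of $f$ and pulling back, we get
\[\rho[Rf_*\Z_p]=\varepsilon_iN_i\,\xi_i\cup f_*\big(c_d(T_f)\cup s_{i-1}(T_f)\big)\quad\text{in }H^{2i-1}(S,\Q_p).\]
Finally, $[Rf_*\cF]=\sum(-1)^q[R^qf_*\cF]$ by additivity. Lemma \ref{lazard} now gives \eqref{mainformula} with $\gamma_i=\varepsilon_iN_i/b_i$.
\end{proof}

\part{Equivariant traces}\label{PII}

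\section{Traces of Cyclic Permutations}

\subsection{An equivariant fixed point formula}

Let $H$ be a finite group and $S$ an admissible scheme. An endomorphism of a dualizable object of $\mathrm{Fun}(BH,D(S))$ has a trace in $\pi_0A_S^{hH}=H^0(S;\Sp^{hH})$. Likewise, if $H$ acts on the fibers of a vector bundle on $Z$, an equivariant automorphism $\phi$ has a class $\langle\phi\rangle\in H^0(Z;\Sp^{hH})$.

\begin{lem}\label{lefschetz}
In Theorem \ref{hoyois}, suppose that $H$ acts on $Y$ over $S$, commutes with $h$, and acts trivially on $Z$. Then the trace of $h$ on $P(Y)$ equals $\int_Z\langle1-dh\rangle$ in $H^0(S;\Sp^{hH})$. In particular, it is zero if $h$ has no fixed points.
\end{lem}
\begin{proof}
Let $V_N$ be the $O$-scheme of fiberwise injective linear maps $O[H]\to O^N$. It is quasi-affine, and $H$ acts freely on it. So $S_N=S\times(V_N/H)$ is an admissible scheme.

The map $S\times V_N\to S$ is a tower of locally trivial fibrations with fibers $\mathbb A^N-\mathbb A^j$, $j<|H|$. It is therefore an isomorphism on mod $p$ cohomology in degrees below $2(N-|H|)$. Using the Postnikov tower of $\Sp$, we get $A_S=\varprojlim A_{S\times V_N}$, and hence $A_S^{hH}=\varprojlim A_{S_N}$. As $\lim^1$ vanishes, it suffices to prove the identity in each $H^0(S_N;\Sp)$.

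Pullback to $S\times V_N$ and descent define a symmetric monoidal functor $\mathrm{Fun}(BH,D(S))\to D(S_N)$. It takes $P(Y)$ to $P(Y_N)$, where $Y_N=(Y\times V_N)/H$. This is a smooth projective $S_N$-scheme, because $Y$ has an $H$-linearized relatively ample line bundle. The endomorphism of $Y_N$ induced by $h$ has regular fixed points, with fixed scheme $Z\times_SS_N$. Theorem \ref{hoyois} over $S_N$ is the required identity.
\end{proof}

\subsection{Characters and cyclic permutations}

Let $\Pi$ be a profinite set and $R=\Sp_\Pi$. Then $\THH(R)=R$, with the trivial action of $\TT$. A map $b$ from a space $B$ to the space $\Perf(R)^\simeq$ of perfect $R$-modules induces a $\TT$-equivariant map $\Si LB\to\THH(R)$. Restricting the action to $C$ gives the \emph{character}
\[\ch_b:\Si(LB)_{hC}\longrightarrow R.\]

Cut the circle into $k$ arcs. A loop $\gamma$ then consists of points $x_1,\dots,x_k\in B$ and paths $x_j\to x_{j+1}$, with indices modulo $k$. This is a $C$-equivariant equivalence $LB\simeq(B^k)^{h\Z}$, where $\Z$ acts on $B^k$ through $\sigma$. Let $\sigma_\gamma$ be the automorphism of $b(x_1)\otimes_R\dots\otimes_Rb(x_k)$ given by transport along the paths, followed by the cyclic permutation of the factors. Since the tensor product is symmetric, these modules with automorphism form a family over $(LB)_{hC}$.

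\begin{lem}\label{fuller}
The character $\ch_b$ is the trace of the family $\sigma_\gamma$, naturally in $\Pi$ and $b$.
\end{lem}
\begin{proof}
Let $\cC=\Perf(R)$. The $k$-fold edgewise subdivision of the cyclic bar construction of $\cC$ is the cyclic bar construction of $\cC^{\otimes k}$, twisted by the cyclic permutation $\sigma$. The group $C$ acts by permuting the $k$ factors. This gives a natural $C$-equivariant equivalence $\THH(\cC)\simeq\THH(\cC^{\otimes k};\sigma)$; see \cite{BHM,CLMPZ}. The same subdivision, applied to spaces, gives $LB\simeq(B^k)^{h\Z}$, compatibly with the map to $\THH(\cC)$.

The tensor product $\cC^{\otimes k}\to\cC$ is equivariant for the trivial action on the target. It therefore induces a $C$-equivariant map
\[\nu:\THH(\cC)\simeq\THH(\cC^{\otimes k};\sigma)\longrightarrow\THH(\cC;\mathrm{id}),\]
with trivial action on the target. By construction, $\nu$ sends the image of $\gamma$ to the class of the pair $(\bigotimes_jb(x_j),\sigma_\gamma)$. Under $\THH(\cC)=R$, the class of a module with an endomorphism is the trace of the endomorphism. So $\nu\circ\ch_b$ is the trace of the family $\sigma_\gamma$.

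It remains to see that $\nu$ is the identity. It is a natural $C$-equivariant endomorphism of the functor $\Pi\mapsto\Sp_\Pi$. By \S\ref{secfam} it is multiplication by an element of $\pi_0\Sp^{hC}$. Take $\Pi$ and $B$ to be points and $b=\Sp$. Then both $\ch_b$ and the trace are $1$, so this element is $1$.
\end{proof}

\subsection{Detection by characters}\label{secdetect}

Let $G$ be a finite group. We regard $\Sp[G]$-modules as functors on $BG$. The modules $\Si\Iso(x,-)$, for $x\in BG$, freely generate $\Perf(\Sp[G])$, and they induce the equivalence $\Si LBG\simeq\THH(\Sp[G])$. Evaluation $BG\times\Perf(\Sp[G])\to\Perf(\Sp)$ gives a $\TT$-equivariant pairing $\Si LBG\otimes\THH(\Sp[G])\to\Sp$, with adjoint
\[\theta:\THH(\Sp[G])=\Si LBG\longrightarrow\Sp^{LBG}.\]
Put $W=(LBG)_{hC}$. A family $P$ of perfect $\Sp[G]$-modules over an admissible $S$ gives compatible maps $BG\to\Perf(\Sp_{\Pi_\bullet})^\simeq$, and so has a character $\ch_P\in H^0(S;\Sp^W)$. By naturality of the pairing, $\ch_P$ is obtained by applying $\theta^{hC}$ to the image of $[P]$ in $H^0(S;\THH(\Sp[G])^{hC})$.

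\begin{lem}\label{detect}
As a $C$-equivariant map, $\theta$ is the direct sum of maps $\Si L'\to\Sp^{L'}$ over the components $L'$ of $LBG$. For each of them, the composite
\[(\Si L')_{hC}\xrightarrow{\rm norm}(\Si L')^{hC}\xrightarrow{\ \theta\ }\Sp^{L'_{hC}}\]
is split injective.
\end{lem}
\begin{proof}
The pairing is the character of the family $(x,x')\mapsto\Si\Iso(x',x)$ over $BG\times BG$. By Lemma \ref{fuller}, its value at $(\gamma,\gamma')$ is the trace of a permutation of the finite set $\prod_j\Iso(x_j',x_j)$. The trace of a family of permutations is the stable cohomotopy class of the finite covering formed by the fixed points. Here the fixed points are the isomorphisms $\gamma'\to\gamma$ in the groupoid $LBG$. So the pairing is the transfer of $1$ along the diagonal $W\to W\times_{BC}W$. This proves the first assertion.

Composing with the norm of $C$ amounts to a further transfer along $W\times_{BC}W\to W\times W$. Write $L'_{hC}=BH$, with $H$ finite. The composite in the statement then corresponds to the transfer of $1$ along the diagonal of $BH$. In other words, it is the norm $\Si BH\to\Sp^{hH}$.

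Let $H_p$ be a Sylow $p$-subgroup of $H$. The norm of $H$ followed by restriction to $H_p$ equals the transfer $\Si BH\to\Si BH_p$ followed by the norm of $H_p$. The transfer is split injective because the index is prime to $p$. The norm of $H_p$ is split injective by the Segal conjecture and the tom Dieck splitting.
\end{proof}

\section{Model Near the Diagonal}

We first compute over $\C$. Let $\mathcal L$ be the line bundle $\cO(1)$ on $\C P^M$, and $x=c_1(\mathcal L)$. Over $S^1\times\C P^M$, the coordinate $z\in S^1$ acts by multiplication on the $C$-equivariant bundle $\mathcal L\otimes\chi^a$. Denote the resulting class by $\langle z\rangle_a\in H^0(S^1\times\C P^M;\Sp^{hC})$. Let $\eta$ be the generator of $H^1(S^1)$.

\begin{lem}\label{model}
There is a sign, independent of $a$ and $M$, such that $\beta_k\langle z\rangle_a=\pm a^{-i}\,\eta\,x^{i-1}$ if $a$ is prime to $p$. If $p$ divides $a$, then $\beta_k\langle z\rangle_a=0$.
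\end{lem}
\begin{proof}
The class $\langle z\rangle_a$ has an evident lift to genuine $C$-equivariant stable cohomotopy. We must find its component in the summand of free orbits. If $p$ divides $a$, the class is inflated from a proper quotient of $C$, so this component is zero. If $a$ is prime to $p$, the class is the restriction of $\langle z\rangle_1$ along the automorphism $\sigma\mapsto\sigma^a$. On the summand $\Si BC$, this restriction is induced by the inverse automorphism, which multiplies $tu^{i-1}$ by $a^{-i}$. So we may assume that $a=1$.

Choose a smooth nondecreasing function $s:[0,\infty)\to[0,1]$ which is $0$ near $0$ and $1$ near $\infty$, with $s(1)=\frac12$ and $s'(1)>0$. The fiberwise map $v\mapsto zv$ of $\mathcal L$ is equivariantly and properly homotopic to
\[v\longmapsto\big(1-s(|v|)+s(|v|)z\big)\,v.\]
This map is the identity near the zero section, which contributes the class $1$. Its other zeros form the unit circle bundle $S(\mathcal L)$ over $\{-1\}\times\C P^M$. They are transverse, and $C$ acts freely on them. By the Pontryagin--Thom construction, the free component is represented by $Q=S(\mathcal L)/C$, with its projection $\pi:Q\to S^1\times\C P^M$ and its classifying map $c:Q\to BC$. Thus
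\[\beta_k\langle z\rangle_1=\pm\pi_*c^*(tu^{i-1}).\]
The line bundle on $Q$ associated with $\chi$ is the pullback of $\mathcal L^{\pm1}$, so $c^*u=\pm x$. The class $c^*t$ has integral $\pm1$ on each fiber of $Q\to\C P^M$. Finally, $\{-1\}\times\C P^M$ is dual to $\pm\eta$. The lemma follows.
\end{proof}

Let $I$ be the augmentation ideal of $\Z[1/p][C]$. The operator $1-\sigma$ is invertible on $I$. For a vector bundle $V$ on an admissible scheme $Z$, put
\[v_k(V)=\beta_k\big\langle1-\sigma\text{ on }V\otimes I\big\rangle\in H^{2i-1}(Z,\Z/k).\]

\begin{prop}\label{cyclo}
Let $k\geq p^2$. There is a sign $\varepsilon(k)$, independent of $Z$ and $V$, such that
\[D_i\,\big(v_k(V)-\varepsilon(k)\,\xi_i\cup s_{i-1}(V)\big)=0\quad\text{in }H^{2i-1}(Z,\Z/k).\]
\end{prop}
\begin{proof}
Both terms commute with pullback. Passing to the flag bundle, and then to the affine bundle of splittings of the flag, we may assume that $V=\mathcal L_1\oplus\dots\oplus\mathcal L_d$. Fix $M\geq i$ and pass to the complements of the zero sections of the bundles $\mathcal L_j^{\oplus(M+1)}$. Then each $\mathcal L_j$ is generated by $M+1$ sections. All these pullbacks are injective on $H^{2i-1}$. We are reduced to the case where $Z=(\mathbb P^M_O)^d$ and $\mathcal L_j$ is $\cO(1)$ on the $j$-th factor.

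Put $x_j=c_1(\mathcal L_j)$. As $O$ has no cohomology above degree $2$, the projective bundle formula gives
\[H^{2i-1}(Z,\Z/k)=\bigoplus_{|\mu|=i-1}H^1\big(O,\Z/k(1-i)\big)\,x^\mu,\]
where $\mu$ runs over multi-indices. Let $\zeta=\zeta_k$ and $O_k=O[\zeta]$. The kernel of restriction from $H^1(O,\Z/k(1-i))$ to $O_k$ is $H^1(\mathrm{Gal}(O_k/O),\Z/k(1-i))$. The central element $1+2p$ of the Galois group acts trivially on this group, and acts on the coefficients by $(1+2p)^{1-i}$. So the kernel is killed by $D_i$.

It now suffices to compute over $O_k$, where we trivialize Tate twists using $\zeta$. Write $\{y\}\in H^1(-,\Z/k)$ for the Kummer class of a unit $y$. The restriction of a corestriction is the sum of the Galois conjugates, so
\begin{equation}\label{resxi}
\xi_i|_{O_k}\equiv\sum_{a\in(\Z/k)^\times}a^{-i}\,\{1-\zeta^a\}\pmod k.
\end{equation}

Over $O_k$ we have $V\otimes I=\bigoplus_{(j,a)\in J}\mathcal L_j\otimes\chi^a$, where $\chi(\sigma)=\zeta$ and $J=\{1,\dots,d\}\times\{1,\dots,k-1\}$. The operator $1-\sigma$ acts on the summand $(j,a)$ by $1-\zeta^a$. Over $\mathbb G_m^J\times Z_{O_k}$, let $z$ be the automorphism which acts on this summand by the coordinate $z_{j,a}$. Then $v_k(V)|_{O_k}$ is the pullback of $\beta_k\langle z\rangle$ along the section $z_{j,a}=1-\zeta^a$.

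The cohomology of $\mathbb G_m^J\times Z_{O_k}$ is free over $H^*(O_k,\Z/k)$, and we may expand
\[\beta_k\langle z\rangle=\sum_{J'\subset J}\ \sum_\mu\ b_{J',\mu}\prod_{(j,a)\in J'}\{z_{j,a}\}\cdot x^\mu,\qquad b_{J',\mu}\in H^{2i-1-2|\mu|-|J'|}(O_k,\Z/k).\]
After pullback along the section, the coefficient of $x^\mu$ lies in $H^{2i-1-2|\mu|}(O_k,\Z/k)$. This group vanishes unless $|\mu|=i-1$, and in that case $|J'|\leq1$. Setting $z=1$ shows that $b_{\emptyset,\mu}=0$.

For $J'=\{(j,a)\}$ and $|\mu|=i-1$, the coefficient $b_{J',\mu}$ is an element of $\Z/k$. To find it, set the other coordinates equal to $1$ and pass to complex points, with $\zeta=e^{2\pi\sqrt{-1}/k}$. By Artin's comparison theorem, pullback to the classical topology takes \'etale Thom spectra to topological ones, compatibly with automorphisms. So Lemma \ref{model} applies. It gives $b_{J',\mu}=\varepsilon(k)\,a^{-i}$ if $a$ is prime to $p$ and $x^\mu=x_j^{i-1}$, and $b_{J',\mu}=0$ otherwise. Therefore
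\[v_k(V)|_{O_k}=\varepsilon(k)\sum_{a\in(\Z/k)^\times}a^{-i}\,\{1-\zeta^a\}\ \sum_{j=1}^dx_j^{i-1}.\]
Comparing with \eqref{resxi} completes the proof.
\end{proof}

\part{Proof of the intermediate results}\label{PIII}

\section{Proof of Theorem \ref{int1}}

Let $E=\Si LBG$, and let $\bar E$ be the cofiber of the cyclotomic map $\Si BG\to E$. Then $\TC(\bar E)$ is the cofiber of $\asm$. Let $\bar L\subset LBG$ be the union of the components of noncontractible loops. Since $G$ is discrete, the constant loops form the remaining component, up to homotopy. Hence $\bar E\simeq\Si\bar L$ as a spectrum with $\TT$-action, and $E\to\bar E$ is split as a map of such spectra.

Put $x=[P(Y)]$, and let $\bar x$ be its image in $H^0(S;\TC(\bar E))$.

\medskip\noindent\emph{Step 1: the character of $P(Y)$ vanishes on $\bar L_{hC}$.}
Let $BH$ be the component of $\bar L_{hC}$ through a loop $\gamma$, given by elements $g_1,\dots,g_k\in G$. Then $g_k\cdots g_1\neq1$. We have $P(Y)^{\otimes k}=P(Y^k)$, equivariantly for $G\wr C$. The group $H$ acts on $Y^k$ through $G\wr C$, and $\sigma_\gamma$ is induced by the $H$-equivariant automorphism
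\[(y_1,\dots,y_k)\longmapsto(g_ky_k,\ g_1y_1,\ \dots,\ g_{k-1}y_{k-1}).\]
A fixed point would satisfy $g_k\cdots g_1y_1=y_1$. This is impossible, because $G$ acts freely on $Y$. The claim follows from Lemmas \ref{fuller} and \ref{lefschetz}.

\medskip\noindent\emph{Step 2: the image of $\bar x$ in $H^0(S;\TR(\bar E))$ is zero.}
Let $\bar x_k\in H^0(S;\bar E^{C_k})$ be the image of $\bar x$. We show by induction on $k$ that it vanishes. Suppose that $k=1$ or that $\bar x_{k/p}=0$. By \eqref{fund}, $\bar x_k$ comes from some $y\in H^0(S;\bar E_{hC})$. By \S\ref{secdetect} and the first assertion of Lemma \ref{detect}, $\theta$ takes the norm of $y$ to the restriction of $\ch_{P(Y)}$ to $\bar L_{hC}$. This is zero by Step 1. The second assertion of Lemma \ref{detect} gives $y=0$, and so $\bar x_k=0$. As $\lim^1$ vanishes, the claim follows.

\medskip\noindent\emph{Step 3: the remaining term.}
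By Step 2, $\bar x=\partial\bar y$ for some $\bar y\in H^{-1}(S;\TR(\bar E))$. By \eqref{tD} and the splitting of $E\to\bar E$, the class $\bar y$ lifts to
\[y=(y_0,y_1,\dots)\in H^{-1}(S;\TR(E))=\prod_{j\geq0}H^{-1}(S;E_{hC_{p^j}}).\]
Put $x'=\partial y$. Then $x-x'$ lies in the image of $\asm$. The image of $x'$ in $H^0(S;\TR(E))$ is zero, and hence so is its image in $H^0(S;E)$.

Since $\lim^1$ vanishes, we can solve $z_j-\trf\,z_{j+1}=y_j$ for all $j\geq1$. Subtracting $(1-\Fr)(0,z_1,z_2,\dots)$ from $y$ does not change $x'$, so we may assume that $y=(y_0,0,0,\dots)$. Then $\Fr^jy=(\varphi^jy_0,0,0,\dots)$.

Let $p^c$ be the $p$-part of the exponent of $G$. The space $LBG$ is the action groupoid of $G$ on itself by conjugation, and $\varphi$ is induced by $g\mapsto g^p$. Hence $\varphi^{c+e}=\varphi^c$, and
\[y'=\sum_{j=c}^{c+e-1}\Fr^jy\]
is fixed by $\Fr$. So $y'$ lifts to $\tilde y\in H^{-1}(S;\TC(E))$. Since $\partial\Fr=\partial$, \eqref{delta} gives $e\,x'=\partial y'=\pm\delta\cdot\tilde y$.

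If $G$ is a $p$-group, then $\varphi^c$ factors through the constant loops. In that case $x'=\partial\Fr^cy$ itself lies in the image of $\asm$.\qed

\section{Proof of Theorem \ref{int2}}

Let $\Lambda=\Z/p^n$ and $G=\GL_r(\Lambda)$. Let $M$ be the standard representation of $G$, and $Y\to X$ the frame bundle of $\cF_n$. An element of $G$ of order prime to $p$ has the same order as its image in $\GL_r(\mathbb F_p)$, and this order divides $p^{r!}-1$. So Theorem \ref{int1} applies with $e=r!$. Write $[P(Y)]=\asm(w)+x'$ accordingly.

The functors $-\otimes_GM$ and $-\otimes_G\Lambda$ induce $\TC(\Sp)$-linear maps $\psi_M,\psi_\Lambda:\TC(\Sp[G])\to\TC(\Lambda)$. Put $\psi=\psi_M-r\,\psi_\Lambda$. By Lemma \ref{perfect},
\begin{equation}\label{psi}
\psi[P(Y)]=[Rf_*\cF_n]-r\,[Rf_*\Lambda].
\end{equation}

We evaluate $\rho_m\psi$ on the two summands of $[P(Y)]$. For degree reasons $\rho_m(\delta)=0$ and $\rk(\delta)=0$. By \eqref{leibniz}, $\rho_m$ vanishes on every multiple of $\delta$. Hence
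\begin{equation}\label{error}
r!\,\rho_m\psi(x')=0.
\end{equation}

Let $\alpha=\rho_m[M]\in H^{2i-1}(BG;\Z/p^m)$. We also write $\iota$ for the unit $\TC(\Sp)\to\TC(\Lambda)$. The map $\psi\circ\asm$ is $\mu\circ\big(([M]-r)\otimes\iota\big)$. Moreover $\rk([M]-r)=0$ and $\rho_m([M]-r)=\alpha$. So \eqref{leibniz} gives
\begin{equation}\label{mainterm}
\rho_m\psi(\asm(w))=(\alpha\otimes\rk\,\iota)(w).
\end{equation}

It remains to identify the right-hand side. View $\alpha$ as a natural transformation $\Z/p^m\to\Z/p^m[2i-1]$ of constant functors on $BG$. It extends to a natural transformation of the exact functors $-\otimes_G\Z/p^m$ and $-\otimes_G\Z/p^m[2i-1]$ on $\Perf(\Sp[G])$. By functoriality of $\THH$ with coefficients in a bimodule, it induces a map
\[\tau_\alpha:\THH(\Sp[G])\longrightarrow\Sigma^{2i-1}\THH(\Z/p^m)\longrightarrow\Sigma^{2i-1}\Z/p^m.\]
This map sends the class of a family $P$ to the trace of $\alpha$ on $P\otimes_G\Z/p^m$. In particular, its restriction to $\Si BG$ is $\alpha$. Since $x'$ vanishes in $\THH$, we get
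\[(\alpha\otimes\rk\,\iota)(w)=\tau_\alpha(\asm(w))=\tau_\alpha[P(Y)].\]
By Lemma \ref{perfect}, $\alpha$ acts on $P(Y)\otimes_G\Z/p^m=Rf_*\Z/p^m$ as the cup product with its pullback to $X$. That pullback is $\rho_m[\cF_n]$. By \eqref{transfer},
\[\tau_\alpha[P(Y)]=f_*\big(c_d(T_f)\cup\rho_m[\cF_n]\big).\]
Together with \eqref{psi}, \eqref{error} and \eqref{mainterm}, this proves the theorem.\qed

\section{Proof of Theorem \ref{int3}}

Let $k\geq p^2$. Apply Lemma \ref{fuller} with $B$ a point. It shows that the image of $[P(X)]$ in $H^0(S;\Sp^{hC})$ is the $C$-equivariant trace of the cyclic permutation on $P(X^k)$.

The fixed scheme of this permutation is the diagonal $X$. Its conormal bundle is the kernel of the sum map $\Omega_f^{\oplus k}\to\Omega_f$, which is $\Omega_f\otimes I$. Since $k$ is invertible on $S$, the fixed points are regular. By Lemma \ref{lefschetz}, the trace is $\int_X\langle1-\sigma\rangle$.

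Now apply $\beta_k$, which commutes with $\int_X$. By \eqref{lambdamodk} and \eqref{transfer},
\[\lambda_i[P(X)]\equiv\pm f_*\big(c_d(T_f)\cup v_k(\Omega_f)\big)\pmod k.\]
We have $s_{i-1}(\Omega_f)=(-1)^{i-1}s_{i-1}(T_f)$. So Proposition \ref{cyclo} gives the asserted identity modulo $k$, with a sign that depends only on $p$, $i$ and $k$. Let $\varepsilon_i$ be a sign which occurs for infinitely many $k$. Passing to the limit over those $k$ proves the theorem.\qed

\section{Curves and Abelian Schemes}

We prove Corollary \ref{cor}. As $i\geq2$, the class $\ell_i$ vanishes on any lisse sheaf that becomes a sum of sheaves of rank one on a finite \'etale cover. For a family of curves this applies to $R^0f_*\Z_p$ and $R^2f_*\Z_p$. So the first assertion is Theorem \ref{main} with $\cF=\Z_p$.

For the second we use the Kummer variety. Let $g$ be the relative dimension of $A$, and $V=R^1\pi_*\Z_p$. Both sides are additive under products, so after replacing $A$ by a power we may assume that $2g>i$. After a finite \'etale base change, we may assume that $A[2]$ is constant. Let $b:B\to S$ be the blowup of $A$ along $A[2]$, with exceptional divisor $D$. The quotient $f:X=B/\{\pm1\}\to S$ is smooth and projective, and $q:B\to X$ is a double cover ramified along $D$. We compute both sides of \eqref{mainformula} for $f$ and $\cF=\Z_p$.

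\medskip\noindent\emph{The left-hand side.}
Rationally, the cohomology of $f$ is the sum of $\Lambda^{\rm even}V$ and of Tate twists of constant sheaves. The class $\ell_i$ corresponds under transgression to a multiple of the invariant polynomial $\tr(y^i)$, and products of invariant polynomials of positive degree correspond to zero. So for an algebraic representation $N$ of $\GL_{2g}$, we have $\ell_i(N)=n\,\ell_i$, where $n$ is determined by
\[\ch_i(N)\equiv n\sum_j\frac{y_j^i}{i!}\quad\text{modulo decomposable symmetric polynomials}.\]
Now $\ch(\Lambda^{\rm even})=\frac12\prod(1+e^{y_j})+\frac12\prod(1-e^{y_j})$. The second product has no term of degree $i<2g$. For the first we use
\[\log\frac{1+e^y}2=\frac y2+\sum_{l\geq2}(1-2^l)\,\zeta(1-l)\,\frac{y^l}{l!}.\]
This gives
\begin{equation}\label{kum1}
\ell_i(Rf_*\Z_p)=2^{2g-1}(1-2^i)\,\zeta(1-i)\,\ell_i(V).
\end{equation}

\noindent\emph{The right-hand side.}
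Let $x_1,\dots,x_g$ be the Chern roots of $\omega^\vee$, and $h=c_1(\cO(D))$. Forms on $X$ with logarithmic poles along the branch divisor pull back to $\Omega_{B/S}(\log D)=b^*\omega\otimes\cO(D)$. The residue sequence then gives
\[q^*T_f=b^*\omega^\vee\otimes\cO(-D)+\cO(2D)-\cO\quad\text{in }K_0(B).\]
Thus $q^*\big(c_g(T_f)\,s_{i-1}(T_f)\big)=Q(h)$, where
\[Q(h)=\Big[(1+2h)\prod_l(1+x_l-h)\Big]_{\deg g}\cdot\Big((2h)^{i-1}+\sum_l(x_l-h)^{i-1}\Big).\]
The divisor $D$ consists of $2^{2g}$ copies of the bundle of lines in $\omega^\vee$, and $h$ restricts to $c_1(\cO(-1))$. Put $w_j=x_j\prod_{l\neq j}(x_l-x_j)$. The pushforward formula for a projective bundle gives
\[b_*Q(h)=2^{2g}\sum_j\frac{Q(x_j)-Q(0)}{w_j},\]
where the sum is read as a symmetric polynomial in the $x_j$. We have
\[Q(x_j)=2w_j\Big((2x_j)^{i-1}+\sum_l(x_l-x_j)^{i-1}\Big),\qquad Q(0)=x_1\cdots x_g\sum_lx_l^{i-1},\qquad\sum_j\frac1{w_j}=\frac1{x_1\cdots x_g}.\]
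As $i-1$ is odd, the terms $(x_l-x_j)^{i-1}$ cancel in pairs. So $b_*Q(h)=2^{2g}(2^i-1)\,s_{i-1}(\omega^\vee)$. Since $q$ has degree $2$,
\begin{equation}\label{kum2}
f_*\big(c_g(T_f)\cup s_{i-1}(T_f)\big)=2^{2g-1}(1-2^i)\,s_{i-1}(\omega).
\end{equation}
Substituting \eqref{kum1} and \eqref{kum2} into \eqref{mainformula} proves the second assertion.\qed

\end{document}
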